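# Hyperbolic structures minimize Hilbert volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Holmes–Thompson volume of the Hilbert metric on a finite-volume convex projective manifold is at least the volume of its Blaschke metric, with equality only for hyperbolic manifolds. We deduce this from an exact formula involving the shape of the domain in coordinates normalized by the affine sphere. It follows that, in every dimension, a hyperbolic structure has strictly smaller Hilbert volume than any non-hyperbolic convex projective structure on the same manifold. On closed surfaces we also prove the sharp inequality $h^2\,\mathrm{Area}\ge2\pi|\chi|$ between volume entropy and Busemann area, for every reversible Finsler metric. This is the two-dimensional case of the Finsler minimal entropy conjecture.

## 1. Introduction

A properly convex domain $\Omega\subset\mathbb{RP}^n$, $n\ge2$, carries two canonical metrics. The **Hilbert metric** is Finsler and explicit. In a bounded affine chart, let $f_x$ be the gauge of $\overline\Omega-x$. The Hilbert norm is
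$$\|v\|_x=\tfrac12\big(f_x(v)+f_x(-v)\big).$$
The **Blaschke metric** $g$ is Riemannian. It comes from the Cheng–Yau affine sphere over $\Omega$ and is rarely explicit. A basic problem is to compare the two sharply.

At a point $x$, the comparison is encoded by a convex body $K_x\subset(T_x\Omega,g)$, the domain seen in affine-sphere coordinates normalized at $x$ (Section 2). Wang [W] proved the fence conjecture of Dumas and Wolf by showing that, for $n=2$ and $x$ a zero of the Pick differential, $K_x$ lies between the disks of radii $2^{-1/4}$ and $2^{1/4}$. We study $K_x$ at all points and in all dimensions, and use it to determine the minimum of Hilbert volume.

Write $|\cdot|$ for Lebesgue measure, $K^\circ$ for the polar body, $\mathbb B$ for the Euclidean unit ball, and $\omega_n=|\mathbb B|$. A reversible Finsler metric with unit balls $B_x$ has Holmes–Thompson and Busemann volumes
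$$d\mathrm{Vol}_{HT}=\frac{|B_x^\circ|}{\omega_n}\,dx,\qquad d\mathrm{Vol}_{Bus}=\frac{\omega_n}{|B_x|}\,dx .$$
The Blaschke–Santaló inequality gives $\mathrm{Vol}_{HT}\le\mathrm{Vol}_{Bus}$. On a convex projective manifold $M=\Omega/\Gamma$, both symbols refer to the Hilbert metric. We call $M$ *hyperbolic* if $\Omega$ is an ellipsoid.

### Previous results

* Benoist and Hulin [BH] proved that the Hilbert and Blaschke metrics are bi-Lipschitz, with a constant depending only on $n$. Tholozan [T] proved that Blaschke distance is less than Hilbert distance plus $1$.
* Adeboye, Bray and Constantine [ABC] proved $\mathrm{Vol}_{Bus}(M)\ge \mathcal D_n\mathrm{Vol}_{hyp}(M)$ for strictly convex structures on closed hyperbolic manifolds of dimension $n\ge3$. Their constant $\mathcal D_n>0$ is not explicit. To my knowledge this was the best bound for $n\geq3$.
* For the Blaschke volume, the sharp bound follows from the Besson–Courtois–Gallot theorem; see Fox [F, Theorem 9.6].
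* For closed surfaces, the sharp Hilbert area bound follows from [T] and the monotonicity of area in the marked length spectrum; see [BCLS, CS]. That argument is two-dimensional. For punctured surfaces, Flamm and Martone [FM] bound $\mathrm{Vol}_{HT}$ below by $\frac38\cdot2\pi|\chi|$ plus a term in the triple ratios.
* Katok [Ka] proved $h^2\mathrm{Area}\ge2\pi|\chi|$ for Riemannian surfaces. Besson, Courtois and Gallot proved the analogue in higher dimensions [BCG1] and conjectured that it extends to Finsler metrics [BCG2]. We use the formulation with Busemann volume, as in [BN, ABC]. The known Finsler and Hilbert versions lose a factor [BN, ABC, AASS]. On surfaces, comparison with the John ellipse loses $\pi/4$.

### New results

For a convex body $K$ in Euclidean space, with $0$ in its interior and gauge $F$, put
$$W(K)=\{v+\eta:\ v\in K,\ \eta\in\partial(\tfrac12F^2)(v)\},$$
where $\partial$ denotes the subdifferential. This set always contains $2\mathbb B$ (Lemma 1).

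**Theorem A.** *Let $M=\Omega/\Gamma$ be a properly convex projective $n$-manifold of finite volume. Then*
$$\mathrm{Vol}_{HT}(M)=\int_M\frac{|W(K_x)|}{|2\mathbb B|}\,d\mathrm{Vol}_g .$$
*Consequently $\mathrm{Vol}_{HT}(M)\ge\mathrm{Vol}_g(M)$, with equality if and only if $M$ is hyperbolic.*

Neither strict convexity nor boundary regularity is assumed. The inequality fails for densities: at the centre of Wang's normalized square, $d\mathrm{Vol}_{HT}/d\mathrm{Vol}_g=2\sqrt2/\pi<1$.

**Theorem B.** *Let $M$ be as in Theorem A, oriented, with $n\ge3$. Let $\Phi:M\to M_0$ be a proper continuous map to a complete oriented hyperbolic $n$-manifold of finite volume. Then*
$$\mathrm{Vol}_{Bus}(M)\ge\mathrm{Vol}_{HT}(M)\ge|\deg\Phi|\,\mathrm{Vol}(M_0).$$
*Either volume equals the right side if and only if $M$ is hyperbolic and $\Phi$ is properly homotopic to a Riemannian covering. In particular, the hyperbolic structure uniquely minimizes each volume among properly convex projective structures on $M_0$.*

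*For $n=2$ one has $\mathrm{Vol}_{HT}(M)\ge-2\pi\chi(M)$, with equality if and only if $M$ is hyperbolic.*

Nonorientable manifolds are handled by their orientation covers. For Busemann volume there is also a pointwise comparison. It is a volume counterpart of Wang's theorem that needs no Pick zero.

**Theorem C.** *For every properly convex $\Omega\subset\mathbb{RP}^n$ and every $x\in\Omega$,*
$$|K_x|\le\omega_n\qquad\text{and}\qquad d\mathrm{Vol}_{Bus}\ge d\mathrm{Vol}_g .$$
*Equality in either inequality at a single point forces $\Omega$ to be an ellipsoid.*

The last result concerns the volume entropy $h$, the exponential growth rate of balls in the universal cover.

**Theorem D.** *Let $S$ be a closed surface with $\chi(S)<0$. Every continuous reversible Finsler metric on $S$ satisfies*
$$h^2\,\mathrm{Vol}_{Bus}(S)\ge2\pi|\chi(S)|.$$
*Suppose the metric is a Hilbert metric, or is smooth and strongly convex. Then equality holds if and only if it is Riemannian of constant curvature.*

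Here "smooth and strongly convex" means that, off the zero section, the squared norm is $C^\infty$ with positive definite fibrewise Hessian. I do not prove the entropy inequality for $n\ge3$, where the conjectures of [BCG2, ABC] remain open.

**Method.** Holmes–Thompson volume is the volume enclosed by the differentials of the horofunctions. We deform the Hilbert horofunctions into functions built from the affine sphere and its conormal. The enclosed volume changes by a divergence, and the new differentials enclose the Blaschke unit ball. The invariance mechanism is the one familiar from the Godbillon–Vey class.

Theorem D uses equivariant families of boundary measures, following Gromov and [BCG1]. We identify the resulting Euler form with the area of a closed curve in a normed plane, and apply Busemann's isoperimetric inequality. A related calibration of Busemann area is due to Burago and Ivanov [BI].

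## 2. Normalized domains

Realize $\Omega$ as a bounded domain in $\mathbb R^n$, and let $\mathcal C$ be the cone over $\Omega\times\{1\}$. We use four known facts.

**(F1)** (Cheng–Yau [CY]; see [L].) There is a unique convex $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ with
$$\det D^2u=(-u)^{-n-2},\qquad u|_{\partial\Omega}=0 .$$
The affine sphere is $r(x)=-(x,1)/u(x)$. Its Blaschke metric $g=-D^2u/u$ is complete. The construction commutes with linear maps of determinant $\pm1$. The conormal $r^*$, defined by $r^*(r)=1$ and $r^*(dr)=0$, is an isometry onto the affine sphere of the dual cone.

**(F2)** (Calabi; see [L].) $\mathrm{Ric}_g\ge-(n-1)g$.

**(F3)** ([BH, Proposition 3.4].) There is $c_n$ such that $c_n^{-1}|v|_g\le\|v\|_x\le c_n|v|_g$. In particular, finiteness of volume means the same thing for all three volumes.

**(F4)** ([BCG1] for closed manifolds, [BCS] in general.) Let $M,M_0$ be complete oriented Riemannian $n$-manifolds of finite volume, $n\ge3$. Suppose $\mathrm{Ric}_M\ge-(n-1)$ and $M_0$ is hyperbolic. Then every proper map $\Phi:M\to M_0$ satisfies $\mathrm{Vol}(M)\ge|\deg\Phi|\mathrm{Vol}(M_0)$. Equality holds exactly when $\Phi$ is properly homotopic to a Riemannian covering.

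The **normalized domain** at $x$ is
$$K_x=\{v\in T_x\Omega:\ r(x)+dr_x(v)\in\overline{\mathcal C}\}.$$
It is a projective image of $\overline\Omega$. Projective automorphisms of $\Omega$ preserve $g$ and the field of bodies $K_x$. The volume, the polar and the set $W$ of $K_x$ are taken with respect to $g_x$.

Put $a_x=-du_x/u(x)$ and $\ell_x(y)=-u(x)-du_x(y-x)$. Strict convexity of $u$ gives $\ell_x>0$ on $\overline\Omega$. Since
$$r+dr(v)=-\frac1u\Big((1+a_x(v))(x,1)+(v,0)\Big),$$
the gauge of $K_x$ is
$$F_x=f_x-a_x.\tag{1}$$
For $y\in\partial\Omega$ this gives
$$F_x(y-x)=1-a_x(y-x)=\frac{\ell_x(y)}{-u(x)}>0.\tag{2}$$

By (1), $\|v\|_x=\frac12(F_x(v)+F_x(-v))$. The dual unit ball of the Hilbert norm is therefore $\frac12(K_x^\circ-K_x^\circ)$, and
$$d\mathrm{Vol}_{HT}=\frac{|K_x^\circ-K_x^\circ|}{|2\mathbb B|}\,d\mathrm{Vol}_g.\tag{3}$$

We also have $(r^*+dr^*(w))(r+dr(v))=1-g(v,w)$. Hence $K_x^\circ$ is the normalized domain of the dual affine sphere. By (F3), $F_x(v)\le2c_n|v|_g$. Applying this to the dual domain as well gives
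$$(2c_n)^{-1}\mathbb B\subset K_x\subset2c_n\mathbb B.\tag{4}$$

## 3. Two functionals of a convex body

Let $\mathcal K$ be the space of convex bodies in Euclidean $\mathbb R^n$ with $0$ in their interior, with the Hausdorff topology. Call a body *smooth* if its boundary is $C^\infty$ with positive curvature. Smooth bodies are dense in $\mathcal K$.

For a Lipschitz map $w=(w^1,\dots,w^n)$ from a closed oriented $(n-1)$-manifold to $\mathbb R^n$, put
$$N_i(w)=(-1)^{i-1}dw^1\wedge\dots\wedge\widehat{dw^i}\wedge\dots\wedge dw^n,\qquad \mathrm{vol}(w)=\frac1n\int\sum_iw^iN_i(w).$$
Thus $N(w)=(N_i(w))_i$ is the vector area element, and $\mathrm{vol}(w)$ is the signed enclosed volume. For smooth families, Stokes' theorem gives the first variation formula
$$\frac d{dt}\mathrm{vol}(w_t)=\int\sum_i\dot w_t^i\,N_i(w_t).\tag{5}$$

For $K\in\mathcal K$ with gauge $F$, and $t\in[0,1]$, define
$$H_t(v)=F(v)+(1-t)F(-v),\qquad \psi(v)=\log\frac{F(v)+F(-v)}{F(v)} .$$
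If $K$ is smooth, define also
$$w_t(v)=\nabla H_t(v)+t\,\frac v{F(v)}.\tag{6}$$
Both $\psi$ and $w_t$ are homogeneous of degree $0$, and we regard them as maps on $S^{n-1}$. The function $H_t$ is the support function of $Q_t=K^\circ+(1-t)(-K^\circ)$. In particular,
$$\mathrm{vol}(w_0)=|K^\circ-K^\circ|.\tag{7}$$

**Lemma 1.** *The function $K\mapsto|W(K)|$ is continuous on $\mathcal K$. One has $W(K)\supset2\mathbb B$, and $|W(K)|=|2\mathbb B|$ if and only if $K=\mathbb B$. For smooth $K$, $|W(K)|=\mathrm{vol}(w_1)$.*

*Proof.* For $z\in\mathbb R^n$, let $P(z)$ be the unique minimizer of $v\mapsto F(v)^2+|z-v|^2$. It is the unique $v$ such that $\eta=z-v$ lies in $\partial(\frac12F^2)(v)$. It is continuous in $(K,z)$, positively homogeneous in $z$, and nonzero for $z\neq0$. With $G=F\circ P$ we obtain
$$W(K)=\{G\le1\},\qquad |W(K)|=\frac1n\int_{S^{n-1}}G^{-n}.$$
This proves continuity.

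Euler's relation gives $\langle v,\eta\rangle=F(v)^2$. Hence
$$|z|^2-4G(z)^2=|v+\eta|^2-4\langle v,\eta\rangle=|z-2P(z)|^2\ge0 .$$
So $W(K)\supset2\mathbb B$. If the volumes agree, then $G(z)=|z|/2$ and $P(z)=z/2$ for all $z$, so $F(z)=|z|$. The converse is clear.

For smooth $K$, the bijection $v\mapsto v+\nabla(\frac12F^2)(v)$ has positive definite derivative away from $0$. It maps $K$ onto $W(K)$ and sends $v/F(v)$ to $w_1(v)$. Thus $w_1$ parametrizes $\partial W(K)$ with the positive orientation. ∎

The next lemma allows us to treat domains with rough boundary.

**Lemma 2.** *The vector*
$$Y(K)=\int_0^1\!\Big(\int_{S^{n-1}}\psi\,N(w_t)\Big)dt,$$
*defined for smooth $K$, extends to a continuous $O(n)$-equivariant map $Y:\mathcal K\to\mathbb R^n$.*

*Proof.* Work in a small neighbourhood of a given body in $\mathcal K$. Choose $R$ so that all the corresponding bodies $Q_t$ lie in $(R-1)\mathbb B$. For $|z|=R$, let $q_t(z)$ be the point of $Q_t$ nearest to $z$, and set
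$$v_t(z)=\frac{z-q_t(z)}{|z-q_t(z)|},\qquad \widetilde w_t=q_t+t\,\frac{v_t}{F(v_t)} .$$
Nearest-point projection is $1$-Lipschitz, and $|z-q_t(z)|\ge1$. So these maps are uniformly Lipschitz. They depend continuously on $K$ in the uniform norm.

Minors of uniformly Lipschitz, uniformly convergent maps converge weak-$*$ in $L^\infty$. (This follows by induction from $dw^1\wedge\dots\wedge dw^k=d(w^1dw^2\wedge\dots\wedge dw^k)$.) By dominated convergence in $t$, the expression
$$\int_0^1\!\Big(\int_{|z|=R}\psi(v_t)\,N(\widetilde w_t)\Big)dt\tag{8}$$
is continuous in $K$.

If $K$ is smooth, then $q_t=\nabla H_t(v_t)$, so $\widetilde w_t=w_t\circ v_t$. The map $v_t$ has degree one because $\langle v_t(z),z\rangle>0$. Hence (8) equals $Y(K)$. By density, these local extensions agree on overlaps.

Finally, let $A\in O(n)$. Replacing a smooth $K$ by $AK$ replaces $w_t$ by $Aw_t\circ A^{-1}$. We have $N(Aw)=(\det A)AN(w)$, and $A^{-1}$ has degree $\det A$ on the sphere. So $Y(AK)=AY(K)$, and this extends by continuity. ∎

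By equivariance, $x\mapsto Y(K_x)$ is a well-defined continuous vector field on $\Omega$, invariant under all projective automorphisms. By (4) and Blaschke's selection theorem, its $g$-length is bounded by a constant depending only on $n$.

## 4. The divergence identity and Theorems A and B

**Proposition 3.** *On every properly convex domain, in the sense of distributions,*
$$|W(K_x)|-|K_x^\circ-K_x^\circ|=\operatorname{div}_gY(K_x).\tag{9}$$

*Proof.* **Step 1: reduction to a smooth boundary.** Keep $u,g,a,\ell$ fixed. Let $D\subset\Omega$ be the interior of a smooth convex body. For $x\in D$, let $f_x^D\ge f_x$ be the gauge of $\overline D-x$. Then $F_x^D=f_x^D-a_x$ is positive away from $0$. It is the gauge of
$$K_x^D=\Big\{\frac{y-x}{1-a_x(y-x)}:\ y\in\overline D\Big\}.$$
This body is smooth, being a projective image of $\overline D$. Formula (2) holds for $F^D_x$ and $y\in\partial D$.

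As $D$ exhausts $\Omega$, we have $K_x^D\to K_x$ locally uniformly in $x$. By Lemmas 1 and 2, it suffices to prove (9) on $D$ for the bodies $K_x^D$. From now on write $f=f_x^D$ and $F=F_x^D$.

**Step 2: three horofunctions.** Let $x\in D$, $y\in\partial D$ and $e=y-x$. Let $y'$ be the other endpoint of the chord through $y$ and $x$, and write
$$x=\rho y+(1-\rho)y' .$$
Then $1/\rho=f(e)+f(-e)=F(e)+F(-e)$. Let $L_y$ be the affine function with unit Euclidean gradient that is positive on $D$ and vanishes at $y$. Define smooth functions on $D\times\partial D$ by
$$\beta^+=\log\frac{-u(x)}{L_y(x)},\qquad \beta^0=\log\frac{\rho}{-u(x)},\qquad \beta^-=-\log\ell_x(y).$$
We compute their differentials in $x$, with $y$ fixed.

The covector $-dL_y/L_y(x)$ supports $\overline D-x$ at $e$ and takes the value $1$ there. So it is $df|_e$, and
$$d_x\beta^+=df|_e-a_x=dF|_e .$$

For every $\tilde x\in D$ we have $L_{y'}(\tilde x)\ge\rho(\tilde x,y)L_{y'}(y)$, because $L_{y'}\ge0$ on $\partial D$. Equality holds at $\tilde x=x$. Hence $d_x\log\rho=dL_{y'}/L_{y'}(x)=-df|_{-e}$, and
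$$d_x\beta^0=-df|_{-e}+a_x=-dF|_{-e}.$$

Next, $d_x\ell_x(y)=-D^2u(e,\cdot)$. By (2),
$$d_x\beta^-=\frac{g(e,\cdot)}{F(e)} .$$

Finally, (2) gives
$$\beta^--\beta^0=-\log\big(\rho F(e)\big)=\psi(e).$$

Set $\beta_t=\beta^++(1-t)\beta^0+t\beta^-$. Identifying vectors and covectors by $g$, we have shown that
$$d_x\beta_t=w_t(e),\qquad \partial_t\beta_t=\psi(e),\tag{10}$$
where $w_t$ and $\psi$ are those of the body $K_x^D$.

**Step 3: variation of the enclosed volume.** Write $\partial_i=\partial/\partial x_i$. For fixed $(x,t)$, consider the map
$$p_t=(\partial_1\beta_t,\dots,\partial_n\beta_t):\partial D\to\mathbb R^n .$$
We claim that $\sum_i\partial_iN_i(p_t)=0$. This sum has one term for each ordered pair $i\ne j$, namely
$$\pm\, d_y(\partial_i\partial_j\beta_t)\wedge\bigwedge_{k\ne i,j}d_y(\partial_k\beta_t).$$
The terms for $(i,j)$ and $(j,i)$ have opposite signs, which proves the claim. By (5) and (10),
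$$\partial_t\mathrm{vol}(p_t)=\int_{\partial D}\sum_i\partial_i(\partial_t\beta_t)\,N_i(p_t)=\sum_i\partial_i\int_{\partial D}\psi(e)\,N_i(p_t).\tag{11}$$

Now use the $g$-orthonormal frame given by the columns of the matrix $g^{-1/2}$. Then $p_t=g^{1/2}w_t$, so
$$\mathrm{vol}(p_t)=\sqrt{\det g}\;\mathrm{vol}(w_t),\qquad N(p_t)=\sqrt{\det g}\;g^{-1/2}N(w_t).$$
The direction of $e$ gives an orientation-preserving diffeomorphism from $\partial D$ to the unit sphere. Integrate (11) over $t\in[0,1]$, and use (7) and Lemma 1. For $K=K_x^D$ we get
$$\sqrt{\det g}\,\big(|W(K)|-|K^\circ-K^\circ|\big)=\sum_i\partial_i\big(\sqrt{\det g}\;Y^i(K)\big),$$
where the $Y^i$ are the components in the chart. This is (9). ∎

**Proof of Theorem A.** All terms of (9) are $\Gamma$-invariant, so (9) holds on $M$. If $M$ is closed, test it against the constant $1$.

In general, completeness provides compactly supported Lipschitz functions $\varphi_j\uparrow1$ with $|d\varphi_j|_g\le1/j$. Since $Y$ is bounded and the volume is finite, $\int_M d\varphi_j(Y)\,d\mathrm{Vol}_g\to0$. In both cases,
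$$\int_M|K_x^\circ-K_x^\circ|\,d\mathrm{Vol}_g=\int_M|W(K_x)|\,d\mathrm{Vol}_g .$$
Together with (3), this is the stated formula.

Lemma 1 now gives the inequality. Equality holds exactly when every $K_x$ is the unit ball. Since $K_x$ is a projective image of $\overline\Omega$, this forces $\Omega$ to be an ellipsoid. For an ellipsoid the two metrics coincide. ∎

**Proof of Theorem B.** For $n\ge3$, Theorem A, (F2) and (F4) give
$$\mathrm{Vol}_{Bus}(M)\ge\mathrm{Vol}_{HT}(M)\ge\mathrm{Vol}_g(M)\ge|\deg\Phi|\,\mathrm{Vol}(M_0).$$
The equality statement follows from those of Theorem A and (F4).

For $n=2$, the curvature $\kappa$ of $g$ is at least $-1$ and the area is finite. Huber's theorem shows that $M$ has finite type. The Cohn-Vossen inequality then gives
$$-2\pi\chi(M)\le-\int_M\kappa\,d\mathrm{Vol}_g\le\mathrm{Vol}_g(M).$$
Now apply Theorem A. Hyperbolic surfaces give equality by Gauss–Bonnet. ∎

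## 5. Proof of Theorem C

We use the relation between polar volumes and second moments exploited by Klartag [Kl].

By (1), the polar of $K_x$, viewed in $T_x^*\Omega$, is a translate of $(\overline\Omega-x)^\circ$. Also $\sqrt{\det g}=(-u)^{-n-1}$. Therefore
$$V(\Omega,x):=|K_x^\circ|=(-u(x))^{n+1}\,|(\overline\Omega-x)^\circ|,$$
where the last volume is measured in the chart. The function $V$ is a projective invariant of the pair $(\Omega,x)$.

The comparison principle shows that $-u_\Omega$ increases with $\Omega$. Moreover $u_{s\Omega}(sx)=s^{n/(n+1)}u_\Omega(x)$. Hence $V(\Omega,0)$ is continuous in $\overline\Omega\in\mathcal K$. By Benzécri's compactness theorem [Bz], every pointed properly convex domain is projectively equivalent to some $(\Omega,0)$ with $\overline\Omega$ in a fixed compact subset of $\mathcal K$. So $V$ attains its maximum over all pointed domains.

Take a maximizing pair and use normalized coordinates. The point is then $0$, we have $\overline\Omega=K_0=:K$, and $u=-1+\frac12|x|^2+O(|x|^3)$. The substitution $\xi\mapsto\xi/(1-x\cdot\xi)$ gives
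$$V(\Omega,x)=(-u(x))^{n+1}\int_{K^\circ}(1-x\cdot\xi)^{-n-1}d\xi .$$
The Euclidean Laplacian of this function at $0$ is nonpositive. This says
$$(n+2)\int_{K^\circ}|\xi|^2d\xi\le n\,|K^\circ| .$$

Write $|K^\circ|=\omega_nR^n$. Among bodies of this volume, the centred ball uniquely minimizes the second moment. So the left side is at least $nR^2|K^\circ|$. Hence $R\le1$, with equality only if $K^\circ=\mathbb B$.

Thus $V\le\omega_n$ for every pair. Any pair with $V=\omega_n$ is a maximizer, so its domain is an ellipsoid. Applying this to the dual domain gives the assertion about $|K_x|$.

Finally, convexity of $t\mapsto t^{-n}$ bounds the $g$-volume of the Hilbert unit ball:
$$|B_x|=\frac1n\int_{S^{n-1}}\Big(\frac{F_x(v)+F_x(-v)}2\Big)^{-n}dv\le|K_x|\le\omega_n .$$
This proves the assertion about densities. ∎

## 6. Proof of Theorem D

Passing to a double cover, assume that $S=X/\Gamma$ is oriented, with $X$ its universal cover. Rescale so that $h=1$. Write $dA=\pi|B_x|^{-1}dx$ for Busemann area, and $d(\cdot,\cdot)$ for the distance on $X$.

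An auxiliary hyperbolic metric gives $X$ a boundary circle $\partial X$. The group $\Gamma$ acts on it minimally and preserves its orientation.

### 6.1. An isoperimetric lemma

The following is Busemann's isoperimetric inequality [Bu], in a form that allows self-intersections. We adapt E. Schmidt's classical proof. Let $J$ be rotation by $\pi/2$, and let $A(c)=\int c_1\,dc_2$ be the signed area of a closed curve.

**Lemma 4.** *Let $B\subset\mathbb R^2$ be the unit ball of a norm, and let $\xi:[0,1]\to B^\circ$ be measurable. Put $m=\int_0^1\xi$ and $c(s)=\int_0^s(\xi-m)$. Then*
$$A(c)\le\frac1{4|B|}.$$
*If equality holds and $B$ is strictly convex, then $m=0$, and there is a Lipschitz homeomorphism $v:\mathbb R/\mathbb Z\to\partial B$ such that, almost everywhere,*
$$\xi\cdot v=1,\qquad v'=2|B|\,J\xi,\qquad \det(v,v')=2|B|.\tag{12}$$

*Proof.* If $m\in\partial B^\circ$, then $\xi$ lies almost everywhere in a supporting line, and $A(c)=0$. Otherwise put $L=J^{-1}(B^\circ-m)^\circ$. Pairing $z$ with $-z$ and using strict convexity of $t^{-2}$, we get
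$$|L|=\frac12\int_{S^1}(\|z\|-m\cdot z)^{-2}dz\ge|B|,$$
with equality only for $m=0$.

We may assume $c_1$ is not constant. Translate $c$ and choose $\lambda>0$ so that the range of $c_1$ is the projection of $\lambda L$ to the first axis. Split $\mathbb R/\mathbb Z$ at a minimum point and a maximum point of $c_1$. On the arc from the minimum to the maximum, let $\bar c(s)$ be the lowest point of $\lambda L$ with first coordinate $c_1(s)$. On the other arc, take the highest point.

Change of variables gives $-\int\bar c_2\,c_1'=\lambda^2|L|$. By the definition of $L$, we have $\det(\bar c,c')=J\bar c\cdot c'\le\lambda$. Therefore
$$A(c)+\lambda^2|L|=\int_0^1\det(\bar c,c')\le\lambda .$$
It follows that $A(c)\le\lambda-\lambda^2|L|\le1/(4|L|)\le1/(4|B|)$.

In the equality case, $m=0$ and $\lambda=1/(2|B|)$. The point $v=J\bar c/\lambda\in B$ satisfies $\xi\cdot v=1$ almost everywhere. By strict convexity, this condition determines $v$ from $\xi$, independently of the choice of axes.

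The first coordinate of $c-\lambda J^{-1}v$ is almost everywhere constant. Repeating the argument with rotated axes shows the same for the second coordinate. So $v$ has a Lipschitz representative satisfying (12). It sweeps out area at the constant rate $|B|$, and hence traverses $\partial B$ exactly once. ∎

### 6.2. Boundary measures

Fix $o\in X$ and $\theta_0\in\partial X$. The critical exponent of $\Gamma$ is $h=1$. Following Patterson, define for $s>1$
$$\mu_x^s=\frac{\sum_{\gamma}e^{-s\,d(x,\gamma o)}\delta_{\gamma\theta_0}}{\sum_\gamma e^{-s\,d(o,\gamma o)}} .$$
These measures satisfy $\mu^s_{\gamma x}=\gamma_*\mu^s_x$ and $\mu_y^s\le e^{s\,d(x,y)}\mu_x^s$.

Along a sequence $s\downarrow1$ they converge weakly for all $x$ in a countable dense set, and hence for all $x$. Call the limits $\mu_x$, and put $\mu=\mu_o$. Choose Radon–Nikodym derivatives on the countable dense set and extend by continuity. This gives
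$$\mu_x=e^{b_\theta(x)}\mu(d\theta),\qquad \mu_{\gamma x}=\gamma_*\mu_x,\qquad b_\theta\text{ is 1-Lipschitz on }X.\tag{13}$$
The argument below applies to any family satisfying (13), with $\mu=\mu_o$ a probability measure.

Let $\nu_x=\mu_x/\mu_x(\partial X)$. By the theorems of Rademacher and Fubini, for almost every $x$ the covector $\xi_\theta=d_xb_\theta\in B_x^\circ$ exists for $\mu$-almost every $\theta$. At such $x$, dominated convergence shows that $\nu$ is differentiable in total variation, with
$$d\nu=(\xi_\theta-m)\,\nu_x,\qquad m=\int\xi_\theta\,\nu_x(d\theta)=d\log\mu_x(\partial X).$$

### 6.3. The inequality

Cut $\partial X$ at a point and identify it with $[0,2\pi)$. For signed measures $\alpha,\beta$ of total mass zero, define the antisymmetric pairing
$$[\alpha,\beta]=\iint\operatorname{sgn}(\theta'-\theta)\,\alpha(d\theta)\,\beta(d\theta').$$
The cyclic orientation of a triple $(\theta_0,\theta,\theta')$ is
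$$\operatorname{sgn}(\theta-\theta_0)+\operatorname{sgn}(\theta'-\theta)+\operatorname{sgn}(\theta_0-\theta').$$
For every $\theta_0$, its integral against $\alpha\otimes\beta$ equals $[\alpha,\beta]$. The pairing is therefore independent of the cut and $\Gamma$-invariant. So
$$E(\nu)=[\partial_1\nu,\partial_2\nu]\,dx_1\wedge dx_2$$
defines a bounded measurable $2$-form on $S$.

Let $\theta(s)$, $0<s<1$, be the nondecreasing quantile function of $\nu_x$, and put
$$c_x(s)=\int_0^s(\xi_{\theta(\sigma)}-m)\,d\sigma .$$
This is a closed curve in $T_x^*X$. Writing $c=c_x$, we have
$$[\partial_1\nu,\partial_2\nu]=\int_0^1\!\!\int_0^1\operatorname{sgn}(s'-s)\,c_1'(s)\,c_2'(s')\,ds\,ds'=2A(c).\tag{14}$$
Atoms do not affect (14). An atom corresponds to an interval $I$ on which $c'$ is constant, and $\operatorname{sgn}(s'-s)$ has integral zero on $I\times I$. Lemma 4 now gives
$$E(\nu)\le\frac{dx}{2|B_x|}=\frac{dA}{2\pi}.\tag{15}$$

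Let $\nu^0_x$ be the visual probability measures of the auxiliary hyperbolic metric. Their logarithmic derivative at $\theta$ is dual to the unit vector pointing to $\theta$. Their curves $c_x$ are thus positively oriented circles of length $1$. By (14), $E(\nu^0)$ is the hyperbolic area form divided by $2\pi$, so its integral is $|\chi(S)|$.

Antisymmetry of the pairing gives
$$E(\nu)-E(\nu^0)=\tfrac12\,d\,[\nu-\nu^0,\ d\nu+d\nu^0].$$
This holds in the sense of distributions: apply the identity $d(p\,dq)=dp\wedge dq$ to the locally Lipschitz densities, and use Fubini's theorem. The $1$-form in brackets is bounded and $\Gamma$-invariant. Hence
$$|\chi(S)|=\int_SE(\nu)\le\frac{\mathrm{Vol}_{Bus}(S)}{2\pi},$$
which is the inequality of Theorem D. Metrics of constant curvature give equality.

### 6.4. Equality

Assume that equality holds and that the metric belongs to one of the two stated classes. In both classes the unit balls are strictly convex. (For Hilbert metrics this follows from the strict convexity of $\Omega$ recalled below.)

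Equality holds in (15) almost everywhere, so (12) applies at almost every $x$. At such a point, $\nu_x$ has no atoms, since $v$ is not constant on any interval. Consequently
$$v_\theta(x):=v\big(\nu_x([0,\theta])\big)$$
defines a continuous surjection $\partial X\to\partial B_x$. For almost every $\theta$, it is the unique unit vector with $db_\theta(v_\theta)=1$. It pushes $\nu_x$ forward to the *cone measure* $\sigma_x$, which gives an arc of $\partial B_x$ the fraction of the area of $B_x$ that the arc subtends.

**Hilbert metrics.** We use the following standard facts; see [Be1, Be2] and [ABC, §3.1].

* The domain $\Omega$ is strictly convex with $C^1$ boundary, and $\partial\Omega\cong\partial X$ equivariantly.
* Each $\gamma\ne1$ in $\Gamma\subset SL_3(\mathbb R)$ has eigenvalues $\lambda_1>\lambda_2>\lambda_3>0$. The tangent line at its attracting point $\theta_+$ is spanned by the first two eigenvectors.
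* The Patterson–Sullivan density satisfies (13), with $-b_\theta$ the Busemann function of the rescaled metric. This function is continuous in $\theta$.
* The group $\Gamma$ is Zariski dense in $SL_3(\mathbb R)$ unless $\Omega$ is an ellipse.

Use the Patterson–Sullivan density. Then $v_\theta(x)$ points from $x$ to $\theta$ for almost every $\theta$. Since the image of $\nu_x$ is $\sigma_x$, the measure $\mu_x$ has a positive continuous density with respect to arclength on $\partial\Omega$.

Let an arc $I$ shrink to $\theta_+$. The ratio $\mu_x(\gamma I)/\mu_x(I)$ tends to the derivative of $\gamma$ along $\partial\Omega$, which is $\lambda_2/\lambda_1$. By (13), it also tends to $e^{-l(\gamma)}$, where $l$ is the translation length in the rescaled metric.

Since $l(\gamma)=l(\gamma^{-1})$, we get $\lambda_2/\lambda_1=\lambda_3/\lambda_2$, so $\lambda_2=1$. Thus $\operatorname{tr}\gamma=\operatorname{tr}\gamma^{-1}$ on $\Gamma$. The group is not Zariski dense, and $\Omega$ is an ellipse.

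**Smooth strongly convex metrics.** Since $m=0$ almost everywhere, $\mu_x(\partial X)\equiv1$. We proceed in three steps, taking divergences with respect to $dA$.

*(i) The fields $v_\theta$ have divergence $-1$.* Integrating (12) gives, in local coordinates and for $\theta<\theta'$,
$$\frac{v_{\theta'}(x)-v_\theta(x)}{|B_x|}=2J\,\nabla_x\mu_x([\theta,\theta']).$$
The right side has zero Euclidean divergence. So $\operatorname{div}v_\theta$ is one distribution $T$, the same for almost every $\theta$. As the divergence of a bounded field, $T$ acts on compactly supported Lipschitz functions.

Symmetry of $\sigma_x$ gives $\int e^{b_\theta}v_\theta\,d\mu=0$. For a test function $\varphi$, we use $db_\theta(v_\theta)=1$ and $\int e^{b_\theta}d\mu=1$ to get
$$0=\iint e^{b_\theta}d\varphi(v_\theta)\,dA\,d\mu=-\int T(e^{b_\theta}\varphi)\,d\mu-\int\varphi\,dA=-T(\varphi)-\int\varphi\,dA .$$
Hence $\operatorname{div}v_\theta=-1$.

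This is a uniformly elliptic quasilinear equation for $b_\theta$. Its flux is the Legendre transform of $db_\theta$, which is Lipschitz, uniformly monotone, and smooth away from the zero section. Moreover $\|db_\theta\|=1$. Difference quotients and the De Giorgi–Nash and Schauder estimates [GT, Chapters 6, 8, 13] show that $b_\theta$ is smooth. By cocompactness, its second derivatives are bounded on $X$. As $b_\theta$ solves the eikonal equation, the flow lines of $v_\theta$ are geodesics.

*(ii) Cone measure is proportional to Liouville measure on almost every fibre.* By (i), $\operatorname{div}(e^{b_\theta}v_\theta)=0$. The measure
$$d\sigma_x\,dA=\int (v_\theta)_*(e^{b_\theta}dA)\,\mu(d\theta)$$
on the unit tangent bundle is therefore invariant under the geodesic flow. Liouville measure is also invariant. Its density $\tau$ with respect to $d\sigma_x\,dA$ is thus smooth and invariant under both $\Gamma$ and the flow.

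The flow of $v_\theta$ increases $b_\theta$ at unit speed and multiplies area by $e^{-t}$. So it contracts vectors tangent to the level curves of $b_\theta$ to zero. The function $\tau\circ v_\theta$ is invariant under this flow and has bounded derivative. Its derivative therefore vanishes on those vectors, and also on $v_\theta$. Hence it is a constant $\tau_\theta$.

By equivariance, $\tau_{\gamma\theta}=\tau_\theta$ almost everywhere. For almost every $x$, the function $\theta\mapsto\tau(v_\theta(x))$ is a continuous representative of $\tau_\theta$. The measure $\mu$ has full support, since its support is closed and $\Gamma$-invariant. So this representative is $\Gamma$-invariant, and hence constant. Thus $\tau$ is constant on $\partial B_x$.

*(iii) The metric is hyperbolic.* Parametrize $\partial B_x$ as in (12), so that $d\sigma_x=ds$. Liouville measure on the fibre is proportional to $\det(\xi,\xi')\,ds$, and hence to $\det(v',v'')\,ds$. So both $\det(v,v')$ and $\det(v',v'')$ are constant.

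The first fact gives $v''=-kv$ for some function $k$. The second makes $k$ constant, so $B_x$ is an ellipse. By continuity, the metric is Riemannian everywhere.

Along the geodesics of $v_\theta$, the function $U=\operatorname{div}v_\theta$ satisfies the Riccati equation $U'+U^2+\kappa=0$, where $\kappa$ is the curvature. Since $U=-1$, we conclude that $\kappa=-1$. ∎
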